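\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fP}{\mathfrak P}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfW}{\mathbf W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\vac}{|0\rangle}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Res}{Res}
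\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\inc}{in}
\DeclareMathOperator{\out}{out}

\begin{document}
\title[Deformed $W$-algebras and quivers with symmetrizer]{The fundamental fields of a deformed $W$-algebra from a quiver with symmetrizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The goal of this paper is to construct the fundamental fields of the deformed $W$-algebra of an arbitrary simple Lie algebra, whose existence was conjectured by Frenkel and Reshetikhin. We define them as equivariant Euler characteristics on the framed moduli spaces of a quiver with potential, whose Jacobian algebra is a generalized preprojective algebra. The second deformation parameter comes from a torus that rescales the potential. We show that these fields are finite sums and commute with both families of screening operators. At $t=1$ they specialize to the $q$-characters of the fundamental representations, and each term acquires a positive integer coefficient. This proves the conjecture in all types.
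\end{abstract}
\maketitle

\section{Introduction}
To a simple Lie algebra $\fg$, Frenkel and Reshetikhin \cite{FR} attached a two-parameter deformation $\bfW_{q,t}(\fg)$ of its $W$-algebra. It consists of the expressions in certain vertex operators $Y_j(z)$ that commute with a family of screening operators, and it led to the theory of $q$-characters \cite{FR2}. The definition does not show that there is any nonconstant such expression. Conjecture~1 of \cite{FR} predicts that for each node $i$ there is a field $T_i(z)\in\bfW_{q,t}(\fg)$ with the following properties.
\begin{enumerate}
\item It is the sum of $Y_i(z)$, of terms
\[
c(q,t)\,\no{Y_i(z)A_{j_1}(zq^{a_1}t^{b_1})^{-1}\cdots A_{j_k}(zq^{a_k}t^{b_k})^{-1}},
\]
and of derivatives of such terms. Here the $A_j(z)$ are the analogues of the simple roots.
\item Each $c(q,t)$ is a rational function, and $c(q,1)$ is a positive integer independent of $q$.
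\item The weights $\omega_i-\alpha_{j_1}-\cdots-\alpha_{j_k}$, counted with the multiplicities $c(q,1)$, are the weights of the fundamental representation $V_{\omega_i}$ of $U_q(\widehat\fg)$.
\end{enumerate}
We prove this conjecture for every $\fg$ and every $i$.

In type $A$ the fields go back to \cite{FF,AKOS}. The field $T_1$ in the classical types is in \cite{FR}, and rank two is treated in \cite{BP}. For simply-laced $\fg$, Nekrasov \cite{Nek} defined $qq$-characters as integrals over Nakajima quiver varieties, and Kimura and Pestun \cite{KP1} identified them with fields of $\bfW_{q,t}(\fg)$. In the other types, fields have been computed by recursive algorithms \cite{KP2,FJM}. With such an algorithm, Assakaf \cite{As} recently proved the conjecture in types $B$ and $C$ and for some nodes in other types. We know of no earlier construction that is independent of the type, and of no proof covering all nodes of $F_4$.

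Our starting point is the idea of Yang and Zhao \cite{YZ} that, outside the simply-laced case, quiver varieties should be replaced by a quiver with potential. Orient the Dynkin diagram of $\fg$. Let $\widehat Q$ be the quiver with an arrow $h_{kj}:j\to k$ for each ordered pair of adjacent nodes, and a loop $B_j$ at each node. With the symmetrizer $l_{jk}=-c_{jk}$ given by the Cartan matrix, put
\begin{equation}\label{eq:W}
W^L=\sum_{j\to k}\big(B_k^{l_{kj}}h_{kj}h_{jk}-B_j^{l_{jk}}h_{jk}h_{kj}\big),
\end{equation}
the sum being over the oriented edges. The Jacobian algebra is the generalized preprojective algebra of Gei\ss, Leclerc and Schr\"oer \cite{GLS}, without nilpotency relations on the loops. In \cite{YZ}, a torus preserving $W^L$ produces the Yangian of $\fg$. We use a larger torus, which rescales $W^L$ by $t^2$. The corresponding grading was studied by Fujita and Murakami \cite{FuM}.

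For each dominant monomial $m$ we define a field $T_m(z)$ by a weighted count of framed representations of $\widehat Q$. The potential makes this count finite (Proposition~\ref{prop:finite}). A Hecke correspondence shows that $T_m(z)$ commutes with the screening operators (Theorem~\ref{thm:screen}). It follows that every $q$-character with spectral parameters in $q^\Z$ lifts to $\bfW_{q,t}(\fg)$ (Theorem~\ref{thm:limit}). The conjecture itself is Theorem~\ref{thm:main}. Along the way we show that the two families of screening operators of \cite{FR} have the same commutant; the proof is in Appendix~\ref{app}. All of these arguments are uniform except that for the positivity in (2), which uses the weights of a certain module type by type.

The count we use is a $K$-theoretic Donaldson--Thomas invariant in the sense of Nekrasov and Okounkov \cite{NO}, and our formula is modelled on that of \cite{Nek}. The varieties on which it is supported are bigraded versions of the quiver Grassmannians in the $q$-character formula of Hernandez and Leclerc \cite{HL}. The same critical loci are used in \cite{VV} to construct representations of quantum loop algebras. We do not consider the other limits of $\bfW_{q,t}(\fg)$ discussed in \cite{FR,FHR}, or whether the $T_i(z)$ generate it.

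\section{The deformed $W$-algebra}
In this section, we recall the definitions of \cite{FR}. We work on the vacuum Fock module, and replace the zero modes by their values.

\subsection{The fields}
Let $(c_{jk})_{j,k\in I}$ be the Cartan matrix of $\fg$, and $(d_j)$ the coprime positive integers with $d_jc_{jk}=d_kc_{kj}$. Write $j\sim k$ if $c_{jk}<0$, and in this case put $l_{jk}=-c_{jk}$ and $b_{jk}=d_jl_{jk}$. If $l_{jk}>1$, then $d_j=1$ and $d_k=l_{jk}$. Let $\K=\C(q,t)$ and $\Gamma=q^\Z t^\Z$. The deformed Cartan matrix has the nonzero entries
\[
C_{jj}(q,t)=q^{d_j}t^{-1}+q^{-d_j}t,\qquad C_{jk}(q,t)=-\frac{q^{l_{jk}}-q^{-l_{jk}}}{q-q^{-1}}\quad(j\sim k).
\]
The Heisenberg algebra has generators $y_j[n]$, $n\ne0$. With $a_k[n]=\sum_jC_{jk}(q^n,t^n)y_j[n]$, its relations are
\[
[a_j[n],y_k[n']]=\tfrac1n(q^{d_jn}-q^{-d_jn})(t^n-t^{-n})\delta_{jk}\delta_{n,-n'}.
\]
It acts on $\pi=\K[y_j[-n]:n>0]$, with vacuum $\vac=1$. Let $\eta_j\in\Gamma$ be defined by $\prod_j\eta_j^{c_{jk}}=q^{-2d_k}t^2$, and put
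\begin{align*}
Y_j(z)&=\eta_j\,\no{\exp\Big(\sum_{n\ne0}y_j[n]z^{-n}\Big)},\\
A_k(z)&=\no{Y_k(zq^{d_k}t^{-1})Y_k(zq^{-d_k}t)\prod_{j\sim k}\ \prod_{s=0}^{l_{jk}-1}Y_j(zq^{l_{jk}-1-2s})^{-1}}.
\end{align*}
Let $\bfH$ be the $\K$-span of the normally ordered products of the fields $(z\partial_z)^kY_j(z\gamma)^{\pm1}$, with $k\ge0$ and $\gamma\in\Gamma$.

\subsection{The screening operators}
For each $j$ there are two screening operators. They are given by the same formula in terms of a pair $(\sigma,\tau)$, which is $(q^{d_j},t)$ for $S_j^+$ and $(t^{-1},q^{-d_j})$ for $S_j^-$. Let $\pi'$ be a copy of $\pi$ on which $Y_j(z)$ acts with the extra factor $\tau^{-2}$. The screening operator $S:\pi\to\pi'$ is the coefficient of $w^{-1}$ in
\[
S(w)=\no{\exp\Big(\sum_{n\ne0}\frac{a_j[n]}{\sigma^n-\sigma^{-n}}w^{-n}\Big)}.
\]
This current satisfies
\begin{equation}\label{eq:diff}
S(x\sigma^{-1})=\sigma^2\tau^{-2}\,\no{A_j(x)S(x\sigma)}.
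\end{equation}
For a monomial $\mathsf m=\no{\prod_rY_{k_r}(z_r)^{u_r}}$, the products $S(w)\mathsf m$ and $\mathsf mS(w)$ are the expansions at $w=\infty$ and at $w=0$ of $\phi_{\mathsf m}(w)\no{S(w)\mathsf m}$, where $\phi_{\mathsf m}$ is given below. Hence
\begin{equation}\label{eq:comm}
[S,\mathsf m]=\Res_w\phi_{\mathsf m}(w)\,\no{S(w)\mathsf m}\,dw,\qquad
\phi_{\mathsf m}(w)=\prod_{r:\,k_r=j}\Big(\frac{w-\tau^{-1}z_r}{w-\tau z_r}\Big)^{u_r}.
\end{equation}
Throughout, $\Res$ denotes the sum of the residues at all poles other than $0$ and $\infty$.

\begin{theorem}\label{thm:two}
A field in $\bfH$ commutes with $S_j^+$ if and only if it commutes with $S_j^-$.
\end{theorem}
This is proved in Appendix~\ref{app}. The \emph{deformed $W$-algebra} $\bfW_{q,t}(\fg)\subset\bfH$ is the space of fields commuting with all $S_j^-$, or equivalently with all $S_j^+$.

\section{The quiver with symmetrizer}
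In this section, we define the fields $T_m(z)$ and show that they are finite sums.

\subsection{The grading}
Give the arrows of $\widehat Q$ the weights
\[
\wt(h_{kj})=q^{-b_{jk}}t,\qquad \wt(B_j)=q^{2d_j}.
\]
The potential \eqref{eq:W} has weight $t^2$, so its Jacobian algebra $\Pi$ is $\Gamma$-graded. Let
\[
K_i=\Pi e_i/\Pi B_ie_i,
\]
with its generator placed in weight $q^{-d_i}t$. We use the following result of Fujita and Murakami \cite[Theorem~A]{FuM}, restated in our normalization. The module $K_i$ is finite-dimensional, and the graded dimensions $\mathsf k_j\in\N[\Gamma]$ of the spaces $e_jK_i$ satisfy
\begin{equation}\label{eq:FuM}
\sum_kC_{jk}(q,t)\,\mathsf k_k=\delta_{j,i}+\delta_{j,i^*}\,q^{-r^\vee\mathsf h^\vee}t^{\mathsf h}.
\end{equation}
Here $r^\vee=\max d_j$, $\mathsf h$ and $\mathsf h^\vee$ are the Coxeter and dual Coxeter numbers, and $\alpha_{i^*}=-w_0\alpha_i$. Since $\det C(q,t)\neq0$, these equations determine the $\mathsf k_j$.

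\subsection{Framed representations}
Fix a dominant monomial $m(z)=\prod_rY_{i_r}(zz_r)$ with $z_r\in q^\Z$. Add to $\widehat Q$ a vertex $\infty$, and for each $r$ two arrows
\[
\xi_r:\infty\to i_r,\quad \xi_r^*:i_r\to\infty,\qquad
\wt(\xi_r)=z_rq^{-d_{i_r}}t,\quad\wt(\xi_r^*)=z_r^{-1}q^{-d_{i_r}}t.
\]
The framed potential $W=W^L+\sum_rB_{i_r}\xi_r\xi_r^*$ again has weight $t^2$. We write an arrow as $a:\out(a)\to\inc(a)$.

For $v\in\N^I$, consider the representations of the framed quiver, with no relations imposed, that have $V_\infty=\C$ and $\dim V_j=v_j$ and are generated by $V_\infty$. The group $\prod_jGL(v_j)$ acts freely on them. The quotient $M_v$ is a smooth quasi-projective variety of even dimension, with an action of the torus whose character group is $\Gamma$. It carries tautological bundles $\cV_j$, and each arrow gives an equivariant map $\wt(a)\cV_{\out(a)}\to\cV_{\inc(a)}$, where $\cV_\infty$ is trivial. The class of its cotangent bundle is
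\begin{equation}\label{eq:cot}
\Omega=\sum_a\wt(a)\,\cV_{\out(a)}\cV_{\inc(a)}^\vee-\sum_{j\in I}\cV_j\cV_j^\vee.
\end{equation}

The fixed points are the $\Gamma$-graded representations. The fixed locus is thus a finite disjoint union of smooth varieties $M_\bfv$, indexed by graded dimension vectors $\bfv=(\bfv_{j,\gamma})$. All weights of such a representation at the vertices of $I$ have positive $t$-degree, so $\xi_r^*=0$ on $M_\bfv$. Every other arrow either raises the $t$-degree, or preserves it and raises the $q$-degree. Hence the graded quiver has no oriented cycles, and $M_\bfv$ is projective. On $M_\bfv$ we have weight decompositions $\cV_j=\bigoplus_\gamma\cV_{j,\gamma}$ and $\Omega=\bigoplus_\gamma\Omega_\gamma$, with $\Omega_1=T^*M_\bfv$.

Write $\lambda(E)=\sum_k(-1)^k\wedge^kE$, extended multiplicatively to virtual bundles. Euler characteristics are defined by localization:
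\begin{equation}\label{eq:loc}
\chi(M_v,\mathcal F)=\sum_\bfv\int_{M_\bfv}\td(M_\bfv)\,\ch\frac{\mathcal F}{\lambda\big(\bigoplus_{\gamma\ne1}\Omega_\gamma\big)}.
\end{equation}
Here a Chern root $u$ of a bundle of weight $\gamma$ contributes $\gamma e^u$ to $\ch$. This definition is compatible with proper pushforward.

\subsection{The definition}
Let $\mathsf S_v$ be the ring of Laurent polynomials over $\K$ in variables $x_{j,1},\dots,x_{j,v_j}$ $(j\in I)$, symmetric for each $j$. An element $f\in\mathsf S_v$ defines a class $f(\cV)$ on $M_v$. For an indeterminate $\kappa$, put
\[
\mu_v^\kappa(f)=\kappa^{\dim M_v/2}\,\chi\big(M_v,\lambda(\kappa^{-1}\Omega)f(\cV)\big)\in\K[\kappa^{\pm1}].
\]
Let $\mu_v$ be its value at $\kappa=t^2$. We define
\begin{equation}\label{eq:T}
T_m(z)=\sum_{v\in\N^I}\mu_v\big(\mathsf m_v(z;x)\big),\qquad
\mathsf m_v(z;x)=\no{m(z)\prod_{j\in I}\prod_{s=1}^{v_j}A_j(zx_{j,s})^{-1}},
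\end{equation}
where $\mu_v$ is applied to each matrix coefficient.

Let $T_\bfv$ be the contribution of $M_\bfv$ to \eqref{eq:T}. It is obtained by substituting $x=\gamma e^u$, expanding in the Chern roots $u$, and integrating. Therefore
\begin{equation}\label{eq:Tv}
T_\bfv=c_\bfv(q,t)\,\no{m(z)\prod_{j,\gamma}A_j(z\gamma)^{-\bfv_{j,\gamma}}}+(\text{derivative terms}),
\end{equation}
where the derivative terms arise from the same product by applying powers of $z\partial_z$ to its factors $A_j(z\gamma)^{-1}$. A term of total order $k$ in $z\partial_z$ comes with a tautological class in $H^{2k}(M_\bfv)$.

The differential $d\tr W$ restricts to a section of $\Omega_{t^2}$ on $M_\bfv$. Let $Z_\bfv$ be its zero scheme. Let $[Z_\bfv]^\vir$ be the localized top Chern class \cite[\S14.1]{Ful}, a cycle class on $Z_\bfv$ of dimension
\[
\delta_\bfv=\dim M_\bfv-\rk\Omega_{t^2}.
\]

\begin{proposition}\label{prop:finite}
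The scheme $Z_\bfv$ parametrizes the graded quotients of $\bigoplus_rz_rK_{i_r}$ of dimension $\bfv$. The contribution of $M_\bfv$ to $\mu_v$ vanishes if $Z_\bfv=\emptyset$ or $\delta_\bfv<0$. In particular $\mu_v=0$ for all but finitely many $v$, and $T_m(z)\in\bfH$.
\end{proposition}
\begin{proof}
As $\xi_r^*=0$ on $M_\bfv$, the derivatives of $W$ in $h_{kj}$ and $B_j$ give the relations of $\Pi$. The derivative in $\xi_r^*$ gives $B_{i_r}\xi_r=0$, and the derivative in $\xi_r$ vanishes. This proves the first claim.

At $\kappa=t^2$, the integrand in \eqref{eq:loc} has the factor $\ch\lambda(t^{-2}\Omega_{t^2})=\prod(1-e^u)$. This is a multiple of the top Chern class of $\Omega_{t^2}$, so the integral is an integral over $[Z_\bfv]^\vir$. The last claim follows because the $K_i$ are finite-dimensional.
\end{proof}

\begin{example}
Let $\fg=B_2$ with $d_1=2$, and $m=Y_1(z)$. The module $K_1$ is uniserial of dimension four, so there are five terms. For the quotient of dimension $(1,1)$, the variety $M_\bfv$ is a point with cotangent weights $q^4$, $q^2$, $q^{-4}t^2$, $q^{-4}t^2$. Hence
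\[
c_\bfv=t^4\,\frac{(1-q^4t^{-2})(1-q^2t^{-2})(1-q^{-4})^2}{(1-q^4)(1-q^2)(1-q^{-4}t^2)^2}
=\frac{(q+q^{-1})(qt^{-1}-q^{-1}t)}{q^2t^{-1}-q^{-2}t}.
\]
This is the coefficient of the term of weight zero in \cite{FR}.
\end{example}

\section{The screening relations}
In this section, we show that $T_m(z)$ lies in $\bfW_{q,t}(\fg)$, and study it at $t=1$. We fix $j\in I$ and write $d=d_j$.

\subsection{The Hecke correspondence}
On $M_v$ put
\[
\mathcal I=\bigoplus_{\inc(a)=j}\wt(a)\cV_{\out(a)},\qquad
\mathcal J=\bigoplus_{\out(a)=j}\wt(a)^{-1}\cV_{\inc(a)}.
\]
The map $\mathcal I\to\cV_j$ is surjective. Let $\cK$ be its kernel, and let $\cN=\mathcal J-\cV_j$. These have the same rank, since the framed quiver is symmetric. For $g\in\mathsf S_v[y^{\pm1}]$ define
\[
\nu_v(g)=\mu_v^\kappa\Big(\Res_y\phi_v(y)\,g\,\frac{dy}{y}\Big),\qquad
\phi_v(y)=\frac{\lambda(\kappa\cN/y)}{\lambda(\cK/y)}.
\]
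The residue is a difference of two expansions, so it lies in $\mathsf S_v[\kappa^{\pm1}]$. Thus $\nu_v(g)\in\K[\kappa^{\pm1}]$.

On each $M_\bfv$, the poles of $\phi_v$ lie at the weights of $\cK$ and at the weights of $\kappa\cV_j$. These two sets are disjoint because $\kappa$ is an indeterminate. Accordingly, $\nu_v=\nu_v^++\nu_v^-$ with values in $\K(\kappa)$, where $\nu_v^+$ collects the first set of poles.

\begin{lemma}\label{lem:hecke}
If $v_j=0$, then $\nu_v^-=0$. For any $v$, put $v'=v+e_j$. Then
\[
\nu_{v'}^-(g)=-q^{-2d}\,\nu_v^+(\iota g),\qquad (\iota g)(y;x)=g(\kappa y;x\cup\{y\}),
\]
where $y$ is adjoined to the variables of colour $j$.
\end{lemma}
\begin{proof}
The first claim is clear. We use primes for objects on $M_{v'}$. Let $\fP$ be the variety of pairs $(V',L)$, where $V'\in M_{v'}$ and $L\subset V'_j$ is a line killed by all arrows leaving $j$, including $B_j$. Let $\cL$ be the tautological line bundle. There are projections $p:\fP\to M_v$, $(V',L)\mapsto V'/L$, and $p':\fP\to M_{v'}$.

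Given $V=V'/L$, the space $V_j'$ is a quotient of the fibre of $\mathcal I$ that surjects onto $V_j$, and it determines $V'$. So $p$ is the bundle of rank one quotients of $\cK$. The map $p'$ identifies $\fP$ with the zero scheme of $\cL\to\mathcal J'$ in the bundle of lines in $\cV'_j$. This section is regular: for fixed $L$, it is a surjective linear function of the arrows. The pushforward formula for projective bundles therefore gives
\[
p_*G(\cL)=\Res_{y\in\cK}\frac{G(y)}{\lambda(\cK/y)}\frac{dy}y,\qquad
p'_*G(\cL)=-\Res_{y\in\cV'_j}G(y)\,\lambda(y\cN'^\vee)\frac{dy}y.
\]
Here the residues are taken at the weights of the indicated bundle, and $G$ is any rational function that is regular there.

Put $D(E)=(-1)^{\rk E}\det E$, so that $\lambda(E)=D(E)\lambda(E^\vee)$. After substituting $\kappa y$ for $y$ in $\nu^-_{v'}$, we obtain
\begin{align*}
\nu_v^+(\iota g)&=\kappa^{\dim M_v/2}\,\chi\Big(\fP,\ \lambda(\kappa^{-1}\Omega)\,\lambda(\kappa\cN/\cL)\,g(\kappa\cL;\cV')\Big),\\
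\nu_{v'}^-(g)&=-\kappa^{\dim M_{v'}/2}\,\chi\Big(\fP,\ \lambda(\kappa^{-1}\Omega')\,\frac{D(\cN'/\cL)}{\lambda(\kappa^{-1}\cK'/\cL)}\,g(\kappa\cL;\cV')\Big).
\end{align*}
On $\fP$ we have $\cV_j'=\cV_j+\cL$. Hence $\cN'=\cN+(q^{-2d}-1)\cL$, and \eqref{eq:cot} gives
\[
\Omega'=\Omega+\cK'/\cL+\cL\,\cN^\vee.
\]
In particular $\dim M_{v'}-\dim M_v=2\rk\cN$. Moreover,
\[
\lambda(\kappa^{-1}\cL\,\cN^\vee)\,D(\cN'/\cL)
=\lambda(\kappa\cN/\cL)\,\frac{D(\cN'/\cL)}{D(\kappa\cN/\cL)}
=q^{-2d}\kappa^{-\rk\cN}\lambda(\kappa\cN/\cL).
\]
Substituting these into the second Euler characteristic gives the claim.
\end{proof}

By Lemma~\ref{lem:hecke} and induction on $v_j$, the functional $\nu_v^+$ takes values in $\K[\kappa^{\pm1}]$. From now on we set $\kappa=t^2$. We then have
\begin{equation}\label{eq:tele}
\nu_{v+e_j}(g)=\nu^+_{v+e_j}(g)-q^{-2d}\nu_v^+(\iota g),\qquad \nu_v=\nu_v^+\ \text{ if }v_j=0.
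\end{equation}

\begin{lemma}\label{lem:end}
Fix $v_k$ for all $k\neq j$. Then $\nu_v^+=0$ for $v_j\gg0$.
\end{lemma}
\begin{proof}
In a graded representation generated by $V_\infty$, a vector at $j$ of $t$-degree $b>1$ requires a vector of $t$-degree $b-1$ at another vertex. Likewise, a vector at another vertex requires some vector of $t$-degree $b-1$. So the $t$-degrees of the weights of $\cK$ lie in an interval $[1,b_0]$ that is independent of $v_j$. Hence $\nu_v^+$ vanishes on the multiples of a polynomial $P_v(y)$ whose roots lie in $\Gamma$ and have $t$-degree in $[1,b_0]$. This holds for indeterminate $\kappa$, with $P_v$ independent of $\kappa$, and so it holds at $\kappa=t^2$.

By Proposition~\ref{prop:finite} we can choose $v$ with $\nu_{v+ke_j}=0$ for all $k\ge1$. Then \eqref{eq:tele} gives $\nu^+_{v+ke_j}=q^{-2dk}\nu_v^+\circ\iota^k$, which vanishes on the multiples of $P_v(t^{-2k}y)$. For $2k\ge b_0$ this polynomial is coprime to $P_{v+ke_j}(y)$, so $\nu^+_{v+ke_j}=0$.
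\end{proof}

\subsection{Commutation}
\begin{theorem}\label{thm:screen}
The field $T_m(z)$ commutes with $S_j^+$ and $S_j^-$ for all $j\in I$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:two} it suffices to treat $S=S_j^-$. Apply \eqref{eq:comm} to $\mathsf m_v(z;x)$, with $w=zy/t$. A factor $Y_j(zx)$ contributes
\[
\frac{1-q^dtx/y}{1-q^{-d}tx/y}
\]
to $\phi_{\mathsf m_v}$. Consequently the factors $A_k(zx)^{-1}$ with $k\sim j$, and $A_j(zx)^{-1}$, contribute respectively
\[
\frac{1-q^{b_{jk}}tx/y}{1-q^{-b_{jk}}tx/y},\qquad
\frac{(1-x/y)(1-q^{-2d}t^2x/y)}{(1-q^{2d}x/y)(1-t^2x/y)}.
\]
Comparing with the weights of the arrows, we find $\phi_{\mathsf m_v}(zy/t)=\phi_v(y)$. Therefore
\[
[S,T_m(z)]=\sum_v\nu_v(g_v),\qquad g_v(y;x)=\frac{zy}t\,\no{S(zy/t)\,\mathsf m_v(z;x)}.
\]
For $S_j^-$, equation \eqref{eq:diff} reads $S(xt)=t^{-2}q^{2d}\no{A_j(x)S(x/t)}$. It gives $\iota g_{v+e_j}=q^{2d}g_v$. By \eqref{eq:tele},
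\[
\nu_{v+e_j}(g_{v+e_j})=\nu^+_{v+e_j}(g_{v+e_j})-\nu_v^+(g_v).
\]
So the sum over $v_j\ge0$ telescopes, and it is zero by Lemma~\ref{lem:end}.
\end{proof}

\subsection{The limit $t=1$}
For a bundle $E$ with Chern roots $u$ and an integer $s$, write $e_s(E)=\prod(s+u)$.

\begin{lemma}\label{lem:reg}
All coefficients of $T_\bfv$ are regular at $t=1$, and those of the derivative terms vanish there. Moreover,
\begin{equation}\label{eq:mass}
c_\bfv(q,1)=\int_{M_\bfv}e_2(\Omega_1^\vee)\prod_{b\ne0}\frac{e_{b-2}(\Omega_{t^b})}{e_b(\Omega_{t^b})}\ \in\Q .
\end{equation}
\end{lemma}
\begin{proof}
Put $t=e^\hbar$, and give $\hbar$ and the Chern roots degree $1$. Consider the factor of the integrand that corresponds to a Chern root $u$ of $\Omega_\gamma$.
\begin{itemize}
\item If $\gamma\notin t^\Z$, it is $(1-\gamma t^{-2}e^u)/(1-\gamma e^u)$, which is $1$ plus terms of positive degree.
\item If $\gamma=t^b$ with $b\ne0$, it is $\frac{(b-2)\hbar+u}{b\hbar+u}$ plus terms of positive degree.
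\item If $\gamma=1$, it is $2\hbar-u$ plus terms of higher degree, after including the Todd class.
\end{itemize}
Thus the integrand starts in degree $\dim M_\bfv$. Its integral against a class in $H^{2k}(M_\bfv)$ is therefore $O(\hbar^k)$. For $k=0$, the constant term is \eqref{eq:mass}.
\end{proof}

At $t=1$ write $Y_{j,a}=Y_j(zq^{-a})$ and $A_{j,a}=A_j(zq^{-a})$. The specialization $\overline T_m$ of $T_m(z)$ is an element of $\mathcal Y=\Q[Y_{j,a}^{\pm1}]$.

We recall two results of Frenkel and Mukhin. Let $\mathcal Y_j$ be the $\mathcal Y$-module with generators $s_a$ $(a\in\Z)$ and relations $s_{a+d}=A_{j,a}s_{a-d}$. Let $\overline S_j:\mathcal Y\to\mathcal Y_j$ be the derivation with $\overline S_j(Y_{k,a})=\delta_{jk}Y_{j,a}s_a$. Then $\bigcap_j\ker\overline S_j$ is spanned by the $q$-characters of finite-dimensional $U_q(\widehat\fg)$-modules \cite[Theorem~5.1]{FM}. In particular, each nonzero element of it has a dominant monomial. Second, $Y_{i,0}$ is the only dominant monomial of $\chi_q(V_{\omega_i})$ \cite[Corollary~4.5]{FM}.

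\begin{theorem}\label{thm:limit}
The element $\overline T_m$ is a linear combination of $q$-characters. Every $q$-character in $\mathcal Y$ is the value at $t=1$ of a field in $\bfW_{q,t}(\fg)$.
\end{theorem}
\begin{proof}
For $S=S_j^+$, the function in \eqref{eq:comm} is
\[
\phi_{\mathsf m}(w)=1+(t-t^{-1})\sum_{r:\,k_r=j}\frac{u_rz_r}{w-z_r}+O\big((t-1)^2\big).
\]
Divide the identity $[S_j^+,T_m(z)]\vac=0$ by $t-t^{-1}$ and set $t=1$. The derivative terms drop out by Lemma~\ref{lem:reg}. What remains is $\overline S_j(\overline T_m)\vac=0$, where $s_a$ stands for $wS_j^+(w)$ at $w=zq^{-a}$. By \eqref{eq:diff}, these operators satisfy the relations of $\mathcal Y_j$.

A basis of $\mathcal Y_j$ is given by the $\mathsf m\,s_a$, with $\mathsf m$ a monomial and $0\le a<2d$. Applied to $\vac$, these give nonzero multiples of exponentials of linear forms in the creation modes. The linear forms are pairwise distinct, because $q^{2d}-1$ divides $(q^{2d}+1)(q^a-q^{a'})$ only if $a\equiv a'$ modulo $2d$. So the exponentials are linearly independent, and $\overline S_j(\overline T_m)=0$. This proves the first claim.

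The element $\overline T_m$ is $m$ plus monomials of lower weight. The second claim follows by induction on the highest weight.
\end{proof}

\section{The fundamental fields}
In this section, we take $m=Y_i(z)$ and write $T_i(z)$ for $T_m(z)$.

\subsection{Main result}
\begin{theorem}\label{thm:main}
Let $\fg$ be any simple Lie algebra and $i\in I$. The field $T_i(z)=Y_i(z)+\sum_{\bfv\ne0}T_\bfv$ is a finite sum of terms of the form \eqref{eq:Tv}, and it lies in $\bfW_{q,t}(\fg)$. Moreover:
\begin{enumerate}
\item[(a)] its value at $t=1$ is $\chi_q(V_{\omega_i})$;
\item[(b)] if $T_\bfv\ne0$, then $c_\bfv(q,1)$ is a positive integer independent of $q$.
\end{enumerate}
Hence Conjecture~1 of \cite{FR} holds.
\end{theorem}

The first assertion follows from Proposition~\ref{prop:finite} and Theorem~\ref{thm:screen}.

For (a), note that every nonzero quotient of $K_i$ contains the image of the generator. So each monomial of $\overline T_i$ other than $Y_{i,0}$ is $Y_{i,0}$ times a product of factors $A_{j,a}^{-1}$, one of which is $A_{i,d_i}^{-1}$. Choose a factor with $a+d_j$ maximal; then $a+d_j>0$. A factor $A_{k,a'}^{-1}$ contains positive powers only of variables $Y_{j',a''}$ with $a''<a'+d_k$. Hence $Y_{j,a+d_j}$ has a negative exponent in the monomial. Thus $\overline T_i-\chi_q(V_{\omega_i})$ has no dominant monomial, and it vanishes by Theorem~\ref{thm:limit}.

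The rest of this section proves (b).

\subsubsection{The weights of $K_i$}
Let $j_a^b$ denote the subspace of $e_jK_i$ of weight $q^{-a}t^b$. Since the Dynkin diagram is a tree, the parity of $b$ is determined by $j$.

\begin{lemma}\label{lem:weights}
If $j_a^b\ne0$, then $a>0$. For fixed $j$ and $a$, the values of $b$ with $j_a^b\neq0$ differ by at most $2$. If $\fg$ is simply laced, then $a=b$ whenever $j_a^b\ne0$. Otherwise $\dim j_a^b\le1$, unless $\fg=F_4$ and $i\in\{2,3\}$.
\end{lemma}
\begin{proof}
We solve \eqref{eq:FuM}. In the simply-laced case the equations involve only $q^{-1}t$.

In types $B_n$ and $C_n$, let $p_r(X)=\sum X^b$, summed over the $b\equiv i+r+1\pmod 2$ with $|i-r|<b<\min(i+r,4n-i-r)$. Substitution shows that the solutions are
\begin{align*}
B_n,\ i<n:&\quad \mathsf k_j=p_j(q^{-2}t)+q^2p_{2n-j}(q^{-2}t);\\
B_n,\ i=n:&\quad \mathsf k_j=q\,p_j(q^{-2}t);\\
C_n:&\quad \mathsf k_j=p_j(q^{-1}t)+q^{-2}p_{2n-j}(q^{-1}t)\ \ (j<n),\qquad \mathsf k_n=q^{-1}p_n(q^{-1}t).
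\end{align*}

In types $G_2$ and $F_4$, the solution is invariant under $(a,b)\mapsto(r^\vee\mathsf h^\vee-a,\mathsf h-b)$, where $(r^\vee\mathsf h^\vee,\mathsf h)$ is $(12,6)$ and $(18,12)$ respectively. The table lists the $j_a$ that occur for $b\le\mathsf h/2$, with multiplicity. We take $d=(3,1)$ for $G_2$ and $d=(2,2,1,1)$ for $F_4$.
\[
\small
\begin{array}{c|cccccc}
b&1&2&3&4&5&6\\\hline
G_2,\ K_1&1_3&2_2\,2_4\,2_6&1_5\,1_7\\
G_2,\ K_2&2_1&1_4&2_5\,2_7\\
F_4,\ K_1&1_2&2_4&3_4\,3_6&2_6\,4_5\,4_7&1_8\,3_6\,3_8&2_8\,2_{10}\\
F_4,\ K_2&2_2&1_4\,3_2\,3_4&2_4\,2_6\,4_3\,4_5&1_6\,3_4\,3_6\,3_6\,3_8&2_6\,2_8\,2_8\,4_7\,4_9&1_8\,1_{10}\,3_8\,3_8\,3_{10}\,3_{10}\\
F_4,\ K_3&3_1&2_3\,4_2&1_5\,3_3\,3_5&2_5\,2_7\,4_6&1_7\,3_7\,3_7\,3_9&2_9\,2_9\,4_8\,4_{10}\\
F_4,\ K_4&4_1&3_2&2_4&1_6\,3_6&2_8\,4_7&3_8\,3_{10}
\end{array}
\]
The claims can be read off from these formulas.
\end{proof}

\subsubsection{The coefficients at $t=1$}
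Let $V=K_i/U$ be a point of $Z_\bfv$. Let $H_b$ be the space of $\Pi$-linear maps $U\to V$ that preserve the $q$-degree and lower the $t$-degree by $b$. By Lemma~\ref{lem:weights}, $H_b=0$ unless $b\in\{0,\pm2\}$. By parity and \eqref{eq:cot}, $\Omega_{t^b}=0$ for odd $b$.

Since $a>0$ for all weights of $V$, the arrow $\xi^*$ vanishes on every deformation of $V$ that preserves the $q$-grading. So, near $V$, the $q$-graded part of the critical locus of $\tr W$ is the scheme of $q$-graded quotients of $K_i$. Its tangent space is $\bigoplus_bH_b$, and it is also the kernel of the Hessian of $\tr W$ in $q$-degree zero. As the Hessian is symmetric, we get exact sequences
\begin{equation}\label{eq:hess}
0\to H_b\to\Omega_{t^b}^\vee\to\Omega_{t^{2-b}}\to H_{2-b}^\vee\to0 .
\end{equation}
For $b=0$ this gives $\delta_\bfv=\dim H_0-\dim H_2$. For $b=-2$ it shows that $H_{-2}$ is a vector bundle on $Z_\bfv$. For $b\le-4$ the middle map is an isomorphism.

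In \eqref{eq:mass}, the factor $e_0(\Omega_{t^2})$ is the top Chern class. For $b\le-2$, pair the factors indexed by $b$ and $2-b$. By \eqref{eq:hess}, their product restricts to $e_{2-b}(H_b)/e_{-b}(H_b)$ on $Z_\bfv$. Hence
\begin{equation}\label{eq:mass2}
c_\bfv(q,1)=\int_{[Z_\bfv]^\vir}\frac{e_2(\Omega_1^\vee)}{e_2(\Omega_{t^2})}\cdot\frac{e_4(H_{-2})}{e_2(H_{-2})}.
\end{equation}

Assume $T_\bfv\ne0$. Then $Z_\bfv\ne\emptyset$ and $\delta_\bfv\ge0$, by Proposition~\ref{prop:finite}. We evaluate \eqref{eq:mass2} in two situations.
\begin{enumerate}
\item[(i)] \emph{$Z_\bfv$ is finite.} Every component has dimension at least $\delta_\bfv$, so $\delta_\bfv=0$ and $[Z_\bfv]^\vir=[Z_\bfv]$. Thus $c_\bfv(q,1)=2^{\rk H_{-2}}\operatorname{length}(Z_\bfv)$, a positive integer.
\item[(ii)] \emph{$H_2=H_{-2}=0$ at every point.} Then $Z_\bfv$ is smooth of dimension $\delta_\bfv$, with tangent bundle $\Omega_1^\vee-\Omega_{t^2}$. Thus $c_\bfv(q,1)$ is the topological Euler characteristic of $Z_\bfv$.
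\end{enumerate}

If $\fg$ is simply laced, we are in case (ii). The loops act by zero on $K_i$, so $Z_\bfv$ is a graded Nakajima quiver variety. It has no odd cohomology \cite[\S7]{Nak}, so its Euler characteristic is positive. If all weight spaces of $K_i$ have dimension at most one, we are in case (i). By Lemma~\ref{lem:weights}, only the two middle nodes of $F_4$ remain.

\subsubsection{The middle nodes of $F_4$}
The following lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}
Let $\fg=F_4$ and $i\in\{2,3\}$. Either $Z_\bfv$ is finite, or $Z_\bfv\cong\PP^1$ and $H_{\pm2}=0$ at every point.
\end{lemma}
\begin{proof}
Write $\alpha=h_{23}$, $\beta=h_{32}$, $B=B_3$ and $\omega=\beta\alpha$. Put $\mathsf x=\alpha\beta$ and $\mathsf z=\alpha B\beta$. Let $g$ be the generator of $K=K_i$. The element $B_1+B_2+B_3^2+B_4^2$ is central in $\Pi$ and kills $g$, so it acts by zero on $K$. The loops commute with $h_{34}$ and $h_{43}$, and the remaining relations are
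\[
h_{12}h_{21}=0,\qquad h_{21}h_{12}=\pm\mathsf x,\qquad h_{34}h_{43}=\pm(B\omega+\omega B),\qquad h_{43}h_{34}=0.
\]
They imply
\begin{equation}\label{eq:F4rel}
\mathsf x^2=0,\qquad B\omega B\omega+B\omega^2B+\omega B\omega B=0.
\end{equation}
They also let us remove from any path its excursions to the vertices $1$ and $4$. So, apart from the line $\C g$,
\begin{equation}\label{eq:span}
2_a^b=\alpha\,3_{a-2}^{b-1},\qquad 3_a^b=\beta\,2_{a-2}^{b-1}+B\beta\,2_a^{b-1},\qquad 4_a^b=h_{43}\,3_{a-1}^{b-1}.
\end{equation}

\emph{Step 1: the two-dimensional weight spaces.} We claim that these form a chain of isomorphisms $P_1\to\cdots\to P_n$, with $n=3$ for $K_3$ and $n=6$ for $K_2$:
\[
K_3:\ 3_7^5\xrightarrow{\alpha}2_9^6\xrightarrow{\beta}3_{11}^7,\qquad
K_2:\ 3_6^4\xrightarrow{\alpha}2_8^5\xrightarrow{\beta}3_{10}^6\xrightarrow{B}3_8^6\xrightarrow{\alpha}2_{10}^7\xrightarrow{\beta}3_{12}^8.
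\]
It suffices to check surjectivity. This follows from \eqref{eq:span} and the table, except for the third and fifth maps in $K_2$. For those, we have $2_6^5=\C\mathsf z^2g$ and $2_{12}^7=\C\mathsf{xzx}g$, and \eqref{eq:F4rel} gives
\[
\beta\mathsf z^2g=-B(\omega B\omega+\omega^2B)\beta g\in BP_3,\qquad
B\beta\,\mathsf{xzx}g=-\beta\mathsf z^2\mathsf xg\in\beta P_5.
\]
This proves the claim.

Identify the spaces $P_s$ along the chain. The subspaces $U\cap P_s$ increase with $s$, so those of dimension one are all equal to a single line $L$. All other weight spaces have dimension at most one. Hence $Z_\bfv$ is a closed subscheme of $\PP^1$ or of a point, and it is either finite or $\PP^1$.

Suppose that $Z_\bfv=\PP^1$. Then $\dim H_0=1$ everywhere. Since $\dim H_0-\dim H_2$ and $\dim H_{-2}$ are constant, it suffices to prove $H_{\pm2}=0$ for general $L$. Note that $U\cap P_1\subset L\subset U\cap P_n$.

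\emph{Step 2: the components of a homomorphism.} Let $\varphi\in H_{\pm2}$. Its components go between the two members of a pair $(j_a^b,j_a^{b+2})$ of nonzero spaces. Neither $P_1$ nor $P_n$ belongs to such a pair. Both components attached to a pair vanish in each of the following situations.
\begin{itemize}
\item \emph{The lower member is a line that some path maps injectively to $P_1$.} As $L$ is general, this line injects into $P_1/(U\cap P_1)$. So it meets $U$ trivially, and no component starts there. The component ending there vanishes because $\varphi$ commutes with the path, and the path kills the upper member.
\item \emph{The upper member is a line that is the image of $P_n$ under some path.} As $L$ is general, it is the image of $U\cap P_n$. So it is zero in $V$, and no component ends there. The component starting there vanishes because $\varphi(U\cap P_n)=0$.
\end{itemize}

For $K_3$ the only pair is $(3_9^5,3_9^7)$. The space $P_1$ has the basis $B\omega^2g$, $\omega B\omega g$, and $3_9^5=\C\omega^2g$. So we are in the first situation.

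For $K_2$ there are seven pairs:
\[
(3_4^2,3_4^4),\ (2_6^3,2_6^5),\ (3_8^4,3_8^6);\qquad
(3_{10}^6,3_{10}^8),\ (2_{12}^7,2_{12}^9),\ (3_{14}^8,3_{14}^{10});\qquad (4_9^5,4_9^7).
\]
The lower members of the first three are spanned by $\beta g$, $\mathsf xg$ and $\beta\mathsf xg$. These map to $B\beta\mathsf xg$, which together with $\beta\mathsf zg$ is a basis of $P_1$. So the first situation applies. For the next three, \eqref{eq:span} gives
\[
3_{10}^8=BP_6,\qquad 2_{12}^9=\alpha BP_6,\qquad 3_{14}^{10}=\beta\alpha BP_6+B\beta\alpha P_6,
\]
so the second situation applies.

For the last pair, $4_9^7=h_{43}P_4$, and $h_{34}$ maps the generator $h_{43}\beta\mathsf xg$ of $4_9^5$ to $\pm\beta\mathsf{zx}g$, a nonzero vector of $P_3$. If $U\cap P_3\subset L$, we argue as in the first situation with the path $h_{34}$, using that $\varphi$ vanishes on $3_{10}^8$. Otherwise $U\supset P_4$. We then argue as in the second situation with the path $h_{43}$, using that $\varphi$ vanishes on $P_4=3_8^6$. Hence $\varphi=0$.
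\end{proof}

\appendix
\section{Comparison of the screening operators}\label{app}
In this appendix, we prove Theorem~\ref{thm:two}. We first reduce it to a statement about the Fock space. That statement is a rank one fact familiar from the deformed Virasoro algebra, and we include a proof.

\begin{lemma}\label{lem:state}
Let $S=S_j^\pm$. A field $\Phi(z)\in\bfH$ commutes with $S$ if and only if $S\,\Phi(z)\vac=0$.
\end{lemma}
\begin{proof}
Since $S\vac=0$, we must show that $[S,\Phi(z)]\vac=0$ implies $[S,\Phi(z)]=0$. Let $\mathcal E$ be the space of linear forms $\sum_{k}\sum_{n\ne0}f_k(n)y_k[n]z^{-n}$ in which each $(\sigma^n-\sigma^{-n})f_k(n)$ is a finite linear combination of functions $n^r\gamma^n$, with $r\ge0$ and $\gamma\in\Gamma$. Such a form is determined by its creation part, that is, by the $f_k(n)$ with $n<0$.

By \eqref{eq:comm} and its derivatives, $z^{-1}[S,\Phi(z)]$ is a finite sum $\sum_\ell\no{P_\ell\,e^\ell}$, with distinct $\ell\in\mathcal E$ and with $P_\ell$ in the symmetric algebra of $\mathcal E$. Applying it to $\vac$ replaces every form by its creation part. Exponentials of distinct linear forms are linearly independent over the polynomials. So if the result vanishes, then all $P_\ell$ vanish.
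\end{proof}

\begin{lemma}\label{lem:ker}
The operators $S_j^+$ and $S_j^-$ have the same kernel in $\pi$.
\end{lemma}
\begin{proof}
The $a_j[-n]$ and the $y_k[-n]$ with $k\ne j$ are polynomial generators of $\pi$, and the latter commute with $S_j^\pm$. So we may replace $\pi$ by $\K[a_j[-n]:n>0]$. Its component of degree $N$ has dimension $P(N)$, the number of partitions of $N$, and $S_j^\pm$ lowers the degree by one.

We first show that $S=S_j^\pm$ is surjective. Put $\varrho=\sigma\tau^{-1}$, which equals $q^{d_j}t^{-1}$ for both signs. In the variables $\zeta_n=a_j[-n]/(\sigma^{-n}-\sigma^n)$,
\[
S(w)=\exp\Big(\sum_{n>0}\zeta_nw^n\Big)\exp\Big(-\sum_{n>0}\frac{(\tau^n-\tau^{-n})(\varrho^n+\varrho^{-n})}{n(\sigma^n-\sigma^{-n})}\,w^{-n}\partial_{\zeta_n}\Big).
\]
At $\tau=1$, the operator $S/(\tau-\tau^{-1})$ becomes a nonzero multiple of $\partial_{\zeta_1}$, plus terms that do not decrease the number of factors in a monomial. This operator is surjective in each degree, and hence so is $S$. Thus the kernel of $S$ in degree $N$ has dimension $P(N)-P(N-1)$.

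It remains to find that many independent vectors in both kernels. Put
\[
\mathsf Y(z)=\varrho^{-1}\,\no{\exp\Big(\sum_{n\ne0}\frac{a_j[n]}{\varrho^n+\varrho^{-n}}z^{-n}\Big)},\qquad
\mathsf T(z)=\mathsf Y(z)+\mathsf Y(z\varrho^{-2})^{-1}=\sum_n\mathsf T_nz^{-n},
\]
and let $\mathsf Y$ act on $\pi'$ with the extra factor $\tau^{-2}$. Then $\no{\mathsf Y(z\varrho)\mathsf Y(z\varrho^{-1})}=A_j(z)$, and \eqref{eq:comm} holds with $\mathsf Y$ in place of $Y_j$. The two terms of $\mathsf T(z)$ give residues at $w=\tau z$ and at $w=\tau\sigma^{-2}z$, which cancel by \eqref{eq:diff}. So $\mathsf T(z)$ commutes with both $S_j^+$ and $S_j^-$, and the vectors
\[
\mathsf T_{-n_1}\cdots\mathsf T_{-n_k}\vac,\qquad n_1\ge\dots\ge n_k\ge2,
\]
lie in both kernels. There are $P(N)-P(N-1)$ of them in degree $N$.

At $t=1$ the annihilation modes vanish, and $\mathsf T_{-n}$ becomes multiplication by
\[
\frac{\varrho^{-1}(1-\varrho^{2-2n})}{\varrho^n+\varrho^{-n}}\,a_j[-n]+(\text{a polynomial in }a_j[-1],\dots,a_j[1-n]).
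\]
The leading coefficient is nonzero for $n\ge2$. So the vectors are linearly independent at $t=1$, and hence over $\K$.
\end{proof}

Theorem~\ref{thm:two} follows by applying Lemma~\ref{lem:ker} to the coefficients of $\Phi(z)\vac$ and using Lemma~\ref{lem:state}.

\begin{thebibliography}{AKOS}
\bibitem[As]{As} H.~Assakaf, \emph{Fundamental fields in the deformed $W$-algebras}, preprint, 2026.
\bibitem[AKOS]{AKOS} H.~Awata, H.~Kubo, S.~Odake, and J.~Shiraishi, \emph{Quantum $W_N$ algebras and Macdonald polynomials}, Comm. Math. Phys. \textbf{179} (1996).
\bibitem[BP]{BP} P.~Bouwknegt and K.~Pilch, \emph{On deformed $W$-algebras and quantum affine algebras}, Adv. Theor. Math. Phys. \textbf{2} (1998).
\bibitem[FF]{FF} B.~Feigin and E.~Frenkel, \emph{Quantum $W$-algebras and elliptic algebras}, Comm. Math. Phys. \textbf{178} (1996).
\bibitem[FJM]{FJM} B.~Feigin, M.~Jimbo, and E.~Mukhin, \emph{Combinatorics of vertex operators and deformed $W$-algebra of type $D(2,1;\alpha)$}, Adv. Math. \textbf{403} (2022).
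\bibitem[FHR]{FHR} E.~Frenkel, D.~Hernandez, and N.~Reshetikhin, \emph{Folded quantum integrable models and deformed $W$-algebras}, Lett. Math. Phys. \textbf{112} (2022).
\bibitem[FM]{FM} E.~Frenkel and E.~Mukhin, \emph{Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001).
\bibitem[FR1]{FR} E.~Frenkel and N.~Reshetikhin, \emph{Deformations of $W$-algebras associated to simple Lie algebras}, Comm. Math. Phys. \textbf{197} (1998).
\bibitem[FR2]{FR2} E.~Frenkel and N.~Reshetikhin, \emph{The $q$-characters of representations of quantum affine algebras and deformations of $W$-algebras}, Contemp. Math. \textbf{248} (1999).
\bibitem[FuM]{FuM} R.~Fujita and K.~Murakami, \emph{Deformed Cartan matrices and generalized preprojective algebras I: finite type}, Int. Math. Res. Not. (2023).
\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
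\bibitem[GLS]{GLS} C.~Gei\ss, B.~Leclerc, and J.~Schr\"oer, \emph{Quivers with relations for symmetrizable Cartan matrices I: Foundations}, Invent. Math. \textbf{209} (2017).
\bibitem[HL]{HL} D.~Hernandez and B.~Leclerc, \emph{A cluster algebra approach to $q$-characters of Kirillov--Reshetikhin modules}, J. Eur. Math. Soc. \textbf{18} (2016).
\bibitem[KP1]{KP1} T.~Kimura and V.~Pestun, \emph{Quiver $W$-algebras}, Lett. Math. Phys. \textbf{108} (2018).
\bibitem[KP2]{KP2} T.~Kimura and V.~Pestun, \emph{Fractional quiver $W$-algebras}, Lett. Math. Phys. \textbf{108} (2018).
\bibitem[Nak]{Nak} H.~Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001).
\bibitem[Nek]{Nek} N.~Nekrasov, \emph{BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and $qq$-characters}, J. High Energy Phys. (2016).
\bibitem[NO]{NO} N.~Nekrasov and A.~Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. \textbf{3} (2016).
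\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot, \emph{Non symmetric quantum loop groups and $K$-theory}, arXiv:2308.01809.
\bibitem[YZ]{YZ} Y.~Yang and G.~Zhao, \emph{The cohomological Hall algebras of a preprojective algebra with symmetrizer}, arXiv preprint, 2019.
\end{thebibliography}
\end{document}
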